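\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\mc}[1]{\mathcal #1}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Upper critical dimension for the depinning of an elastic interface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the quenched Edwards--Wilkinson equation, which describes a
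$d$-dimensional lattice interface driven through a random medium. It has been
predicted since the early 1990s that the interface at the depinning transition is
rough below four dimensions and flat above. We show that, in stationary Gaussian
or bounded media of any strength, the formula given by dimensional reduction is an
upper bound for the fluctuations of the interface, with the optimal constant. For
$d\ge5$ the heights therefore have bounded variance, and there is a translation
invariant equilibrium at the critical force. For $d\le3$ the roughness exponent is
at most $(4-d)/2$, and it is at least $(4-d)/3$ in Gaussian media of random field
type. The main step of the proof replaces the height, which is discontinuous
because of avalanches, by a Lipschitz function with the same law.
\end{abstract}

\maketitle

\section{Introduction}

An elastic interface pushed through a disordered medium stays at rest until the
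applied force exceeds a critical value $f_c$. This \emph{depinning transition} is
observed for magnetic domain walls, contact lines and crack fronts, and is a basic
example of a critical phenomenon out of equilibrium (see the review \cite{W}). Its
standard model is the \emph{quenched Edwards--Wilkinson equation}
\begin{equation}\label{eq:qew}
\partial_tu_x=\Delta u_x+f-F_x(u_x),\qquad x\in\Z^d,
\end{equation}
where $u_x\in\R$ is the height above the site $x$, and the pinning forces
$F_x(\cdot)$ are independent stationary processes. This article concerns the size
of the fluctuations of the interface at the transition. In a system of side $N$
they are expected to be of order $N^\zeta$, where $\zeta$ is called the
\emph{roughness exponent}.

The first prediction is due to Larkin \cite{L}. If each $F_x$ is a random constant
of variance $\sigma^2$, the equation is linear and its equilibrium satisfies
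\begin{equation}\label{eq:larkin}
\Var(u_z)=\sigma^2\sum_yG_{zy}^2,
\end{equation}
where $G$ is the Green function. This gives $\zeta=(4-d)/2$ for $d<4$. For
height-dependent forces, formal perturbation theory reproduces \eqref{eq:larkin}
to all orders, a phenomenon known as \emph{dimensional reduction} \cite{EL,PS}.
That computation ignores the existence of many equilibria, and its conclusion is
not believed to be correct. Using the functional renormalization group, Nattermann,
Stepanow, Tang and Leschhorn \cite{NSTL} and Narayan and Fisher \cite{NF} predicted
that the upper critical dimension is four, so that $\zeta=0$ for $d\ge4$, and that
$\zeta=(4-d)/3$ to first order in $4-d$. The next order was computed in
\cite{CLW}. Simulations give $\zeta\approx1.26$, $0.75$ and $0.35$ for $d=1,2,3$
\cite{RHK}.

We prove that \eqref{eq:larkin} remains true as an inequality, at every strength
of the disorder. Combined with a lower bound, this shows that the upper critical
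dimension for the roughness is four.

\medskip

The mathematical literature on driven interfaces deals mostly with the existence
of the two phases. Dirr, Dondl and Scheutzow \cite{DDS} proved pinning at small
force. Coville, Dirr and Luckhaus \cite{CDL} excluded pinning at large force, and
Dondl and Scheutzow \cite{DS} obtained a positive speed in that regime. Bodineau
and Teixeira \cite{BT} gave a finite size criterion for positive speed in discrete
models. These works do not bound the roughness at the transition, and we are not
aware of an earlier proof that the critical interface of \eqref{eq:qew} is flat in
any dimension.

More is known for interfaces at equilibrium. The case of height-independent forces
is studied in \cite{DHP}. The closest result to ours is due to Dembin, Elboim,
Hadas and Peled \cite{DEHP}. They proved that the \emph{ground state} of a harmonic
surface in a stationary random potential is localized for $d\ge5$ and delocalized
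for $d\le4$. Their localization proof rests on the concentration of the minimal
energy. Two obstacles prevent us from following this route.

First, a driven interface does not minimize the energy. It stops at the first
equilibrium that it meets, and the predicted exponents differ from those of the
ground state.

Second, the heights are discontinuous functions of the medium. An arbitrarily small
change in one function $F_x$ can start an avalanche that moves a large part of the
interface. The \emph{mean} effect of an additional force at $x$ is known exactly
from the statistical tilt symmetry \cite{SVBO}, which is also a basic tool in
\cite{DEHP}. However, the usual concentration inequalities require a bound on the
second moment of this effect, or on its maximum.

Our solution is to rearrange the height monotonically in each of the variables
$F_x$, one after the other. This does not change its law. The tilt symmetry acts
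separately on each variable and preserves its distribution, so it is erased by the
rearrangement. As a result, the identity for the mean response turns into a
pointwise Lipschitz bound for the rearranged function. Coordinatewise rearrangement
is a classical device, used for instance in Gaussian symmetrization \cite{E}. The
fact that it absorbs translations underlies the compression method for sumsets
\cite{BL}. Its combination with the tilt symmetry is the new ingredient here.

The remaining arguments adapt known ideas. The lower bound is a change of measure in
the spirit of \cite{CCFS} and of the delocalization proof in \cite{DEHP}, and the
inequality $\zeta\ge(4-d)/3$ that it yields is the Harris-type criterion of the
physics literature \cite{NSTL,NF}. To relate finite systems to the critical force
of the infinite one, we glue local supersolutions by taking minima, as in
\cite{DDS}. We do not determine $\zeta$ for $d\le3$, nor the logarithmic
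correction for $d=4$.

\medskip

Section~\ref{sec:model} contains the definitions and the statements. The
rearrangement is carried out in Section~\ref{sec:rearr}, and is applied in
Section~\ref{sec:DR} to prove the dimensional reduction bound
(Theorem~\ref{thm:DR}). Section~\ref{sec:rough} deals with the roughness
(Theorem~\ref{thm:rough}), and Section~\ref{sec:crit} with the critical force on
$\Z^d$ (Theorem~\ref{thm:crit}). A standard estimate on Green functions is proved
in Appendix~\ref{app:green}.

\section{Model and results}\label{sec:model}

\subsection{Notation and conventions}

\begin{itemize}
\item $V$ is a finite set. Vectors of $\R^V$ are ordered coordinatewise. We write
$\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the Euclidean product and norm,
$\|\cdot\|_\infty$ for the supremum norm, $(\delta_x)$ for the canonical basis and
$\one$ for the vector of ones.
\item $\Delta v_x=\sum_{y\sim x}(v_y-v_x)$ is the Laplacian of $\Z^d$. We set
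$Q_N=\{-N,\dots,N\}^d$ and $\partial Q_N=Q_N\setminus Q_{N-1}$. The size $N$ is
always an integer larger than $1$.
\item $C(\R)$ carries the topology of locally uniform convergence, and $\mc C$ is
its Borel subspace of functions that are $o(|r|)$ as $|r|\to\infty$.
\item A \emph{medium} is a family $F=(F_x)$ of elements of $\mc C$, and $F_x$ is its
\emph{column} at $x$. Media are ordered pointwise. For vectors $v,a,h$, we write
$F(v)$ for the vector $(F_x(v_x))_x$, and we define the media $F+a$ and
$\theta_hF$ by
\[
(F+a)_x(r)=F_x(r)+a_x,\qquad(\theta_hF)_x(r)=F_x(r+h_x).
\]
\item $\Phi$ is the standard normal distribution function.
\item The constants $c,C\in(0,\infty)$ depend only on $d$ and on the law of one
column. Their values may change from line to line.
\end{itemize}

\subsection{The driven interface}

\subsubsection{The random medium}
The columns are independent. Their common law $\mu$ is that of a stationary process
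with continuous paths. We fix $\sigma>0$ and always assume one of the following.
\begin{enumerate}
\item[(G)] The process is centered Gaussian, with variance $\sigma^2$.
\item[(B)] The process takes its values in $[-\sigma,\sigma]$.
\end{enumerate}
In both cases $\sup_{[0,1]}|F_x|$ is integrable, so that $\mu(\mc C)=1$ by the
Borel--Cantelli lemma. No decay of correlations in the height is required, and
periodic forces with uniform random phases are allowed. For the lower bounds only,
we use the following assumption, which describes media of random field type.
\begin{enumerate}
\item[(G+)] Assumption (G) holds, and the covariance $\Gamma(r)=\E[F_x(0)F_x(r)]$
is non-negative and integrable.
\end{enumerate}

\subsubsection{Elastic forces}
An \emph{elastic matrix} on $V$ is a symmetric positive definite matrix $A$ such
that $A_{xy}\le0$ for $x\ne y$. Its inverse $G$ has non-negative entries, as one
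sees from the series $G=\sum_{j\ge0}\eta(I-\eta A)^j$ with $\eta>0$ small. We set
\[
B(z)=\sum_{y\in V}G_{zy}^2 .
\]
Given an external force $g\in\R^V$, which may depend on time, the interface evolves
according to
\begin{equation}\label{eq:dyn}
\partial_tu=-Au+g-F(u).
\end{equation}
There are two standard finite versions of \eqref{eq:qew}, both with $V=Q_N$ and
$g=f\one$.
\begin{itemize}
\item In the \emph{Dirichlet setting}, $A=-\Delta$ with zero values outside $Q_N$.
\item In the \emph{periodic setting}, $Q_N$ is viewed as a torus of side $2N+1$,
with Laplacian $\Delta^{\rm per}$, and $A=A_N:=N^{-2}I-\Delta^{\rm per}$. The
interface is then pulled by weak springs attached at height $N^2f$.
\end{itemize}
We will often use the following consequence of the sign condition:
\begin{equation}\label{eq:touch}
\text{if $v\le v'$ and $v_x=v'_x$, then $(Av)_x\ge(Av')_x$.}
\end{equation}

\subsubsection{The first equilibrium}
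A \emph{supersolution} for $(F,g)$ is a vector $v\in\R^V$ such that
$Av+F(v)\ge g$. The next lemma gathers the static form of Middleton's no-passing
rule \cite{Mid} and the tilt symmetry.

\begin{lemma}\label{lem:min}
For all $F\in\mc C^V$ and $g\in\R^V$ there is a smallest supersolution
$u=u(F,g)$. It solves $Au+F(u)=g$, and it is a measurable, non-increasing function
of $F$. Moreover, for all $a,h\in\R^V$,
\begin{equation}\label{eq:tilt}
u(F+a,g)=u(F,g-a),\qquad u(F,g+Ah)=h+u(\theta_hF,g).
\end{equation}
\end{lemma}

\begin{proof}
The vector $e=G\one$ has positive entries. Since the columns are sublinear, $te$ is
a supersolution for large $t$. Let $v$ be any supersolution, and let
$t=\max_y(-v_y/e_y)$ be attained at $x$. Applying \eqref{eq:touch} to $-te\le v$
gives $(Av)_x\le-t$, hence $t\le F_x(-te_x)-g_x$. This bounds $t$ from above in
terms of $F$ and $g$. The set of supersolutions is thus non-empty, closed and
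bounded from below. By \eqref{eq:touch} it is stable under pairwise minima. A
minimizer $u$ of $\langle\one,v\rangle$ on this set is therefore its smallest
element. If the inequality $Au+F(u)\ge g$ were strict at some $x$, we could lower
$u_x$ slightly and keep a supersolution. Hence equality holds.

We have $u_z\le r$ if and only if, for some integer $R$, there is a supersolution
$v\in[-R,R]^V$ with $v_z\le r$. For fixed $R$ this is a closed condition on $F$,
which proves measurability. Increasing $F$ enlarges the set of supersolutions, which
proves monotonicity. The first identity in \eqref{eq:tilt} is clear. The second one
holds because $v$ is a supersolution for $(F,g+Ah)$ if and only if $v-h$ is one for
$(\theta_hF,g)$.
\end{proof}

The interface $u(F,g)$ is the first equilibrium met when coming from far below. It
is the state obtained by raising the force quasi-statically from $-\infty$. Since
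$\theta_hF$ has the same law as $F$, \eqref{eq:tilt} gives
\begin{equation}\label{eq:tiltlaw}
u(F,g+a)\overset{\rm law}{=}u(F,g)+Ga .
\end{equation}
In particular, the law of the centered interface $\bar u=u-\E u$ does not depend on
$g$ (integrability is part of Theorem~\ref{thm:DR}). There is thus no parameter to
tune in finite volume. Theorem~\ref{thm:crit} confirms, in the periodic setting,
that the interface places itself at the critical point.

\subsection{Main results}

The first theorem holds for every elastic matrix.

\begin{theorem}[Dimensional reduction bound]\label{thm:DR}
Let $g\in\R^V$ and $\psi\in[0,\infty)^V$. Set $X=\langle\psi,u(F,g)\rangle$ and
$\varrho=\sigma\|G\psi\|$. Then $X$ is integrable, and
\begin{equation}\label{eq:DR}
\Var(X)\le\varrho^2,\qquad
\E\big[e^{\lambda(X-\E X)}\big]\le e^{\lambda^2\varrho^2/2}
\quad\text{for all }\lambda\in\R .
\end{equation}
Under {\rm(G)}, we have more generally $\E\,\Psi(X-\E X)\le\E\,\Psi(\varrho Z)$ for
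every convex $\Psi:\R\to\R$, where $Z$ is standard normal.

If the columns are almost surely locally Lipschitz, the same bounds hold for
$X=\langle\psi,u(t)\rangle$ at every time $t\ge0$. Here $u(\cdot)$ is the solution
of \eqref{eq:dyn} with an arbitrary continuous deterministic force $g(\cdot)$,
started from $u(F,g(0))$.
\end{theorem}

For $\psi=\delta_z$ we obtain $\Var(u_z)\le\sigma^2B(z)$. The constant is optimal,
since equality holds in Larkin's model \eqref{eq:larkin}. By the last assertion,
the bound is also uniform in the driving speed.

To state the consequences on $\Z^d$, we define
\[
b_N=\begin{cases}N^{4-d}&\text{if }d\le3,\\ \log N&\text{if }d=4,\\
1&\text{if }d\ge5.\end{cases}
\]

\begin{theorem}[Roughness]\label{thm:rough}
In both the Dirichlet and the periodic setting, for all $N$ and $f$,
\begin{equation}\label{eq:upper}
\max_z\Var(u_z)\le Cb_N,\qquad\E\|\bar u\|_\infty\le C\sqrt{b_N\log N}.
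\end{equation}
If $d\le3$ and {\rm(G+)} holds, then
\begin{equation}\label{eq:lower}
\max_z\Var(u_z)\ge c\,\frac{N^{(4-d)/2}}{\sqrt{\log N}},\qquad
\E\|\bar u\|_\infty\ge cN^{(4-d)/3}.
\end{equation}
\end{theorem}

Let $\zeta$ be any limit point of $\log(1+\E\|\bar u\|_\infty)/\log N$. The theorem
gives $\zeta=0$ for $d\ge4$ and, under (G+),
\[
\frac{4-d}3\le\zeta\le\frac{4-d}2\qquad\text{for }d\le3 .
\]

\begin{remark}\label{rem:long}
The proof also applies to long range elasticity, that is, to the elastic matrix
$N^{-\alpha}I+(-\Delta^{\rm per})^{\alpha/2}$ with $0<\alpha<2$. The variance is
then bounded for $d>2\alpha$. For $d<2\alpha$ one gets $\zeta\le(2\alpha-d)/2$ and,
under (G+), $\zeta\ge(2\alpha-d)/3$. The case $d=\alpha=1$ is the usual model of
contact lines and crack fronts, for which these bounds read
$\frac13\le\zeta\le\frac12$.
\end{remark}

Our last result concerns the infinite lattice. As in \cite{DDS}, we say that
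\eqref{eq:qew} is pinned if it has a non-negative supersolution. We set
\[
H_f=\inf\big\{v_0\;:\;v\in[0,\infty)^{\Z^d},\ -\Delta v+F(v)\ge f
\text{ on }\Z^d\big\},
\]
with $\inf\emptyset=\infty$. The sets $\{H_f<r\}$ are projections of closed sets,
so $H_f$ is measurable on the completed probability space. The \emph{critical force}
is
\[
f_c=\sup\{f\in\R\;:\;H_f<\infty\text{ almost surely}\}.
\]
We also denote by $f_N=\E[F_0(u_0)]$ the mean pinning force on $u(F,0)$ in the
periodic setting.

\begin{theorem}[The critical point]\label{thm:crit}
The force $f_c$ is finite, and $H_f=\infty$ almost surely for $f>f_c$. Furthermore:
\begin{enumerate}[\rm(i)]
\item $|f_N-f_c|\le CN^{-2}\sqrt{b_N\log N}$ for all $N$.
\item For $0<\delta<\frac12$,
\[
\E[H_{f_c-\delta}]\le C\begin{cases}
\delta^{-(4-d)/d}\,|\log\delta|^{2/d}&\text{if }d\le3,\\
|\log\delta|&\text{if }d=4,\\
|\log\delta|^{1/2}&\text{if }d\ge5.\end{cases}
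\]
\item If $d\ge5$, the medium can be coupled with a random function $u:\Z^d\to\R$ so
that the law of $(F,u)$ is invariant under the translations of $\Z^d$,
\[
-\Delta u+F(u)=f_c\quad\text{on }\Z^d,
\]
and $\E[e^{\lambda u_0}]\le e^{C\lambda^2}$ for all $\lambda\in\R$.
\end{enumerate}
\end{theorem}

\section{Correspondence with a Lipschitz function}\label{sec:rearr}

This section does not involve the interface. We fix a Borel linear subspace
$\mc S$ of $\mc C$ which contains the constants, is invariant under shifts, and
satisfies $\mu(\mc S)=1$. For $t>0$ we set $\kappa(t)=t$ under (G), and
$\kappa(t)=2$ under (B).

\begin{proposition}[Rearrangement]\label{prop:rearr}
Let $\varphi\in[0,\infty)^V$, and let $X:\mc S^V\to\R$ be measurable and
non-decreasing. Assume that for all $x\in V$ and $a>0$ there exists $h\in\R^V$ such
that
\begin{equation}\label{eq:gauge}
X(F+a\delta_x)=X(\theta_hF)+a\varphi_x\qquad\text{for all }F\in\mc S^V.
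\end{equation}
Then there is a measurable function $X^*:\R^V\to\R$ whose law under the standard
Gaussian measure is that of $X(F)$, and such that
\begin{equation}\label{eq:lip}
0\le X^*(s+t\delta_x)-X^*(s)\le\sigma\kappa(t)\varphi_x
\qquad\text{for all }s\in\R^V,\ x\in V,\ t>0.
\end{equation}
\end{proposition}

For a measurable $Y:\mc S\to\R$ and $s\in\R$, consider the quantile
\[
q_s(Y)=\inf\{r\in\R\;:\;\mu(Y\le r)\ge\Phi(s)\}.
\]
It is finite and non-decreasing in $s$, and
\begin{equation}\label{eq:quantile}
q_s(Y)\le r\quad\Longleftrightarrow\quad\mu(Y\le r)\ge\Phi(s).
\end{equation}
In particular, $q_Z(Y)$ has the same law as $Y$ when $Z$ is standard normal.
Assumptions (G) and (B) enter the proposition only through the following lemma,
whose proof is given at the end of the section.

\begin{lemma}\label{lem:one}
If $Y:\mc S\to\R$ is measurable and non-decreasing, then for all $s\in\R$ and
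$t>0$,
\[
q_{s+t}(Y)\le q_s\big(Y(\,\cdot+\sigma\kappa(t))\big).
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:rearr}]
Identify $V$ with $\{1,\dots,n\}$. Given a measurable function $Y$ on
$\R^{j-1}\times\mc S^{n-j+1}$, define $R_jY$ on $\R^j\times\mc S^{n-j}$ by
\[
(R_jY)(s_1,\dots,s_j;F_{j+1},\dots,F_n)
=q_{s_j}\big(Y(s_1,\dots,s_{j-1};\,\cdot\,,F_{j+1},\dots,F_n)\big).
\]
This function is measurable, by \eqref{eq:quantile} and Fubini's theorem. Set
$X_0=X$, $X_j=R_jX_{j-1}$ and $X^*=X_n$. Let the $s_i$ be standard normal and the
$F_i$ have law $\mu$, all independently. Then $X_j$ and $X_{j-1}$ have the same
conditional law given $(s_i)_{i<j}$ and $(F_i)_{i>j}$. Hence $X^*$ has the law of
$X$.

On each of the spaces $\R^j\times\mc S^{n-j}$, we let $\theta_h$ shift the remaining
columns $F_i$ by $h_i$ and leave the real variables unchanged. On $\R^n$ it is
therefore the identity. The operators $R_j$ have three properties.
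\begin{enumerate}[(a)]
\item They preserve pointwise inequalities and commute with the addition of
constants.
\item The operator $R_j$ commutes with any substitution in the variables other than
the $j$-th one, since these are only parameters in its definition.
\item We have $R_j(Y\circ\theta_h)=(R_jY)\circ\theta_h$. Indeed, the shifts of the
columns $i>j$ are covered by (b). The shift of the column $j$ preserves $\mu$, so it
does not change any quantile.
\end{enumerate}

Fix $x$ and $t>0$. Let $a=\sigma\kappa(t)$, and let $h$ be given by
\eqref{eq:gauge}. We apply $R_1,\dots,R_{x-1}$ to both sides of \eqref{eq:gauge}. By
(a), (b) and (c), the function $X_{x-1}$ is non-decreasing in $F_x$ and satisfies
\[
X_{x-1}(s_{<x};F_x+a,F_{>x})=(X_{x-1}\circ\theta_h)(s_{<x};F_x,F_{>x})+a\varphi_x
\]
for all values of the variables. Next we apply Lemma~\ref{lem:one} to
$Y=X_{x-1}(s_{<x};\cdot\,,F_{>x})$. The last identity and (c) give
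\begin{align*}
X_x(s_{<x},s_x+t;F_{>x})&\le q_{s_x}\big(Y(\,\cdot+a)\big)\\
&=(X_x\circ\theta_h)(s_{<x},s_x;F_{>x})+a\varphi_x .
\end{align*}
Finally we apply $R_{x+1},\dots,R_n$ to this inequality, and obtain
\[
X^*(s+t\delta_x)\le(X^*\circ\theta_h)(s)+a\varphi_x=X^*(s)+a\varphi_x .
\]
This is the upper bound in \eqref{eq:lip}. The lower bound holds because $X_x$ is
non-decreasing in $s_x$, and this property is preserved by $R_{x+1},\dots,R_n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:one}]
Under (B), let $\sigma$ also denote the constant function with that value. For
$\mu$-almost every $\omega$ we have $Y(\omega)\le Y(\sigma)\le Y(\omega+2\sigma)$.
The number $Y(\sigma)$ thus lies between the two quantiles.

Under (G), let $\mc H$ be the Cameron--Martin space of $\mu$. Its elements are the
functions $k(r)=\E[F_x(r)\xi]$, where $\xi$ belongs to the closed linear span of the
values of $F_x$ in $L^2$, and $\|k\|_{\mc H}^2=\E[\xi^2]$. By the Cauchy--Schwarz
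inequality,
\begin{equation}\label{eq:CM}
\sup_r|k(r)|\le\sigma\|k\|_{\mc H}.
\end{equation}
We use two classical facts (see \cite[Sections 2.4 and 4.3]{Bog}). First, $\mc H$ is
contained in every Borel linear subspace of full measure, hence in $\mc S$. The
second is the Gaussian isoperimetric inequality \cite{Bor,ST}: if $\mc K$ is the
closed unit ball of $\mc H$ and $D$ is a Borel set with $\mu(D)\ge\Phi(s)$, then
every Borel set containing $D+t\mc K$ has measure at least $\Phi(s+t)$.

Let $r=q_s(Y(\cdot+\sigma t))$ and $D=\{\omega\in\mc S:Y(\omega+\sigma t)\le r\}$, so
that $\mu(D)\ge\Phi(s)$. If $\omega\in D$ and $k\in\mc K$, then
$\omega+tk\le\omega+\sigma t$ by \eqref{eq:CM}, and thus $Y(\omega+tk)\le r$. It
follows that $\mu(Y\le r)\ge\Phi(s+t)$, that is, $q_{s+t}(Y)\le r$.
\end{proof}

\section{Proof of Theorem \ref{thm:DR}: Dimensional reduction bound}\label{sec:DR}

\subsection{The first equilibrium}
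The conclusions are unchanged if $X$ is replaced by $-X$, so we consider
$X(F)=-\langle\psi,u(F,g)\rangle$ on $\mc C^V$. Since $\psi\ge0$, this function is
non-decreasing by Lemma~\ref{lem:min}. Given $x$ and $a>0$, set $h=-aG\delta_x$. By
\eqref{eq:tilt},
\begin{equation}\label{eq:kick}
u(F+a\delta_x,g)=u(F,g+Ah)=h+u(\theta_hF,g).
\end{equation}
Hence \eqref{eq:gauge} holds with $\varphi=G\psi$. It is therefore enough to prove
the bounds for the function $X^*$ of Proposition~\ref{prop:rearr}.

Under (B), changing the coordinate $s_x$ changes $X^*$ by at most
$2\sigma\varphi_x$. In particular $X^*$ is bounded. The bounded differences
inequality \cite{McD} gives
\[
\log\E\big[e^{\lambda(X^*-\E X^*)}\big]
\le\frac{\lambda^2}8\sum_x(2\sigma\varphi_x)^2=\frac{\lambda^2\varrho^2}2 ,
\]
and the variance bound follows by letting $\lambda\to0$.

Under (G), \eqref{eq:lip} yields
\[
|X^*(s)-X^*(s')|\le\sigma\sum_x\varphi_x|s_x-s'_x|\le\varrho\|s-s'\|.
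\]
We conclude by a standard argument for Lipschitz functions of Gaussian vectors. Let
$W$ be a Brownian motion in $\R^V$, with semigroup $(P_t)$. The continuous
martingale $M_t=P_{1-t}X^*(W_t)$ has quadratic variation
\[
\tau=\int_0^1\|\nabla P_{1-t}X^*(W_t)\|^2\,dt\le\varrho^2
\]
at time $1$. By the Dambis--Dubins--Schwarz theorem, $M_1-M_0=\beta_\tau$, where
$\beta$ is a real Brownian motion in a filtration $(\mc G_t)$ for which $\tau$ is a
stopping time. As $\beta_\tau=\E[\beta_{\varrho^2}\mid\mc G_\tau]$, Jensen's
inequality gives $\E\,\Psi(M_1-M_0)\le\E\,\Psi(\varrho Z)$ for convex $\Psi$. This
contains \eqref{eq:DR}.

\subsection{The moving interface}
Let $\mc S$ be the space of locally Lipschitz elements of $\mc C$. For
$F\in\mc S^V$, equation \eqref{eq:dyn} started from $u(F,g(0))$ has a unique
solution $u(t;F)$, which is global because the columns are sublinear. The solution
at time $t$ depends continuously on the medium and the initial condition, so
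$u(t;F)$ is measurable in $F$. It remains to check monotonicity and
\eqref{eq:kick}, after which the argument above applies without change.

Let $F\le F'$, with solutions $u$ and $u'$, and set $D=(u'-u)_+$. Then $D(0)=0$ by
Lemma~\ref{lem:min}. The sign condition on $A$ gives
$\langle D,A(u'-u)\rangle\ge\langle D,AD\rangle\ge0$. On a bounded time interval we
thus have
\[
\frac12\frac d{dt}\|D\|^2\le-\langle D,F(u')-F(u)\rangle\le\ell\|D\|^2,
\]
where $\ell$ is a Lipschitz constant of the columns of $F$ on an interval
containing both trajectories. Hence $D=0$, and $u(t;\cdot)$ is non-increasing.

With $h=-aG\delta_x$, the function $u(t;F+a\delta_x)-h$ solves \eqref{eq:dyn} in the
medium $\theta_hF$. By \eqref{eq:kick} it starts from $u(\theta_hF,g(0))$. By
uniqueness it equals $u(t;\theta_hF)$, as required. \qed

\section{Proof of Theorem \ref{thm:rough}: Roughness}\label{sec:rough}

Besides Theorem~\ref{thm:DR}, we need two results. The first is proved in
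Appendix~\ref{app:green}.

\begin{lemma}\label{lem:green}
In both settings, $cN^{4-d}\le\max_zB(z)\le Cb_N$.
\end{lemma}

\begin{proposition}[Lower bound on the fluctuations]\label{prop:lower}
Assume {\rm(G+)}. For every elastic matrix, every $g\in\R^V$ and every $z\in V$,
\[
\big(\E|\bar u_z|\big)^2\,\big(1+\E\|\bar u\|_\infty\big)\ge cB(z),
\]
where $c>0$ depends only on $\Gamma$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:rough}]
Theorem~\ref{thm:DR} with $\psi=\delta_z$ and Lemma~\ref{lem:green} give the variance
bound in \eqref{eq:upper}. With Markov's inequality and a union bound, they also
give
\begin{equation}\label{eq:tail}
\P\big(\|\bar u\|_\infty>r\big)\le2(2N+1)^de^{-cr^2/b_N}\qquad\text{for all }r>0.
\end{equation}
The second bound in \eqref{eq:upper} follows by integration.

Now let $d\le3$, assume (G+), and set $M=\E\|\bar u\|_\infty$. If $z$ maximizes $B$,
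Proposition~\ref{prop:lower} yields
\[
\Var(u_z)(1+M)\ge cN^{4-d}\qquad\text{and}\qquad M^2(1+M)\ge cN^{4-d}.
\]
The first inequality and \eqref{eq:upper} give the variance bound in
\eqref{eq:lower}. The second one shows that $M\ge c$, and then that
$M^3\ge cN^{4-d}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
We weaken the medium in a slab that contains the interface. If the slab is thin,
this barely changes the law of the medium, whereas by the tilt symmetry it must
displace the interface.

Write $m=\E u$, and fix $R>10\,\E\|\bar u\|_\infty$ and $t>10\,\E|\bar u_z|$. Let $E$
be the closed set of media $F$ for which $(F,g)$ has a supersolution $v$ with
\[
\|v-m\|_\infty\le R\qquad\text{and}\qquad v_z\le m_z+t .
\]
Taking $v=u(F,g)$ and using Markov's inequality, we get $\P(F\in E)\ge0.8$.

Let $\gamma=\int_0^1\Gamma>0$ and $J_x=[m_x-R,m_x+R+1]$, and define
\[
k_x(r)=\frac1\gamma\int_{J_x}\Gamma(r-r')\,dr' .
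\]
This is the element of $\mc H$ associated with $\xi=\gamma^{-1}\int_{J_x}F_x$. Since
$\Gamma$ is even, non-negative and integrable,
\[
k_x\ge1\ \text{ on }[m_x-R,m_x+R],\qquad
\|k_x\|_{\mc H}^2\le\frac{2R+1}{\gamma^2}\int_\R\Gamma .
\]
Set $a=2t\,G\delta_z/B(z)$. Then $a\ge0$, $(Ga)_z=2t$ and $\|a\|^2=4t^2/B(z)$.
Consider the medium $\widetilde F$ with columns $F_x-a_xk_x$.

If $\widetilde F\in E$, the corresponding vector $v$ satisfies $Av+F(v)\ge g+a$.
Hence $u_z(F,g+a)\le m_z+t$, and \eqref{eq:tiltlaw} gives
\[
\P(\widetilde F\in E)\le\P(\bar u_z\le-t)\le0.1 .
\]
The laws of $F$ and $\widetilde F$ are thus at total variation distance at least
$0.7$. By the Cameron--Martin formula their relative entropy equals
$\frac12\sum_xa_x^2\|k_x\|_{\mc H}^2$. Pinsker's inequality therefore gives
\[
2(0.7)^2\le\frac12\sum_xa_x^2\|k_x\|_{\mc H}^2\le\frac{Ct^2(1+R)}{B(z)} .
\]
We conclude by letting $R$ and $t$ decrease to their lower limits.
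\end{proof}

\section{Proof of Theorem \ref{thm:crit}: The critical point}\label{sec:crit}

\subsection{Strategy of the proof}
Since $\bar u$ is much smaller than $N^2$, the springs of the periodic setting exert
an almost constant force. The periodic interface is therefore almost an equilibrium
of \eqref{eq:qew} at force $f_N$. By the tilt symmetry we may also give it any
prescribed shape, and then compare it with other supersolutions.

In this section $u(F,g)$ always refers to the matrix $A_N$ and to the columns in
$Q_N$. By translation invariance on the torus, $\E\,u(F,0)$ is a constant vector.
Taking expectations in $A_Nu+F(u)=0$ shows that it equals $-N^2f_N\one$. For
$p\in\R^{Q_N}$, define
\[
U[p]=u(F,f_N\one+A_Np).
\]
By \eqref{eq:tiltlaw}, $U[p]-p$ has the same law as $\bar u$. Set
\[
w_N=K\sqrt{b_N\log N},\qquad\eps_N=w_N/N^2 .
\]
By \eqref{eq:tail}, we can choose the constant $K$ so that, for all $N$ and $p$,
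\begin{equation}\label{eq:good}
\P\big(\|U[p]-p\|_\infty>w_N\big)\le N^{-d-3}.
\end{equation}
The explicit form of $b_N$ shows that, for $3\le N\le M$,
\begin{equation}\label{eq:w}
w_N\le w_M\le(M/N)^2w_N,\qquad\sum_{j\ge0}\eps_{2^jN}\le C\eps_N .
\end{equation}
In particular $\eps_N$ is non-increasing for $N\ge3$. Let $C_1=8d+1$ and
$C_2=15d+2$.

\begin{definition}
An \emph{$N$-barrier at $z\in\Z^d$} is a function $\beta:z+Q_N\to[0,\infty)$ such
that $\beta_z\le2w_N$, $\beta\ge4w_N$ on $z+\partial Q_N$, and
\[
-\Delta\beta+F(\beta)\ge f_N-C_1\eps_N\quad\text{on }z+Q_{N-1}.
\]
\end{definition}

We deduce the theorem from three lemmas, which are proved in
Section~\ref{sec:lemmas}.

\begin{lemma}[Pinning below $f_N$]\label{lem:pin}
For all $N$ and $z$, there is an $N$-barrier at $z$ with probability at least
$1-N^{-d-3}$.
\end{lemma}

\begin{lemma}[Depinning above $f_N$]\label{lem:depin}
Fix $N$ and $R\ge w_N$. With probability at least $1-N^{-d-3}$, every
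$v:Q_N\to[0,\infty)$ such that
\[
-\Delta v+F(v)\ge f_N+C_2R/N^2\quad\text{on }Q_{N-1}
\]
satisfies $v_0\ge R$.
\end{lemma}

\begin{lemma}[Gluing]\label{lem:glue}
Let $D\subset\Z^d$, and assume that there is an $N(z)$-barrier at every $z\in D$.
Assume also that each site lies in finitely many of the cubes $z+Q_{N(z)}$, and that
\begin{equation}\label{eq:slow}
w_{N(y)}<2w_{N(z)}\qquad\text{for all }z\in D\text{ and }y\in D\cap(z+Q_{N(z)}).
\end{equation}
Then there is $v:D\to[0,\infty)$ such that $v_x\le2w_{N(x)}$ for all $x\in D$, and
\[
-\Delta v_x+F_x(v_x)\ge\inf_{z\in D}\big(f_{N(z)}-C_1\eps_{N(z)}\big)
\]
at every $x\in D$ whose neighbors all belong to $D$.
\end{lemma}

\subsection{Proof of the theorem}

\subsubsection*{Step 1: convergence of $f_N$}
Let $N$ be large and $N/2\le M\le2N$. Set $R=4w_N$, so that $R\ge w_M$ by
\eqref{eq:w}. With probability at least
\[
1-(4N+1)^dN^{-d-3}-M^{-d-3}>0,
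\]
there is an $N$-barrier at every site of $Q_M$, and the conclusion of
Lemma~\ref{lem:depin} holds at size $M$. On this event, Lemma~\ref{lem:glue} with
$D=Q_M$ provides $v\ge0$ such that $v_0\le2w_N<R$ and
$-\Delta v+F(v)\ge f_N-C_1\eps_N$ on $Q_{M-1}$. This is possible only if
\[
f_N-C_1\eps_N<f_M+C_2R/M^2\le f_M+16C_2\eps_N .
\]
Exchanging the roles of $M$ and $N$, we get $|f_M-f_N|\le C\eps_N$ for
$N\le M\le2N$. Summing over dyadic scales with \eqref{eq:w} extends this bound to
all $M\ge N$. Hence $f_N$ has a finite limit $f_\infty$, and
\begin{equation}\label{eq:rate}
|f_N-f_\infty|\le C\eps_N .
\end{equation}
Enlarging $C$ covers the finitely many small values of $N$.

\subsubsection*{Step 2: no pinning above $f_\infty$}
Let $f>f_\infty$ and $R_N=N^2(f-f_N)/C_2$. Then $R_N\to\infty$, and $R_N\ge w_N$ for
large $N$. Lemma~\ref{lem:depin} gives $\P(H_f<R_N)\le N^{-d-3}$, so that
$H_f=\infty$ almost surely.

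\subsubsection*{Step 3: pinning below $f_\infty$}
By \eqref{eq:rate} there is a constant $C_3$ such that
$f_N-C_1\eps_N\ge f_\infty-C_3\eps_N$ for all $N$. Given $\delta\in(0,\frac12)$, let
$L_\delta$ be the smallest integer $L\ge10$ with $C_3\eps_L\le\delta$. Fix
$L\ge L_\delta$ and set
\[
N(z)=L+\lfloor\|z\|_\infty/10\rfloor,\qquad z\in\Z^d .
\]
Each site lies in finitely many cubes $z+Q_{N(z)}$. If $y\in z+Q_{N(z)}$, then
$N(y)\le1.1N(z)+1\le1.2N(z)$, so \eqref{eq:slow} follows from \eqref{eq:w}. By
Lemma~\ref{lem:pin}, all the required barriers exist outside an event of probability
at most $\sum_zN(z)^{-d-3}\le CL^{-3}$. Lemma~\ref{lem:glue} with $D=\Z^d$ then
yields
\[
\P\big(H_{f_\infty-\delta}>2w_L\big)\le CL^{-3}\qquad\text{for all }L\ge L_\delta .
\]
In particular $H_{f_\infty-\delta}<\infty$ almost surely. Together with Step 2, this
shows that $f_c=f_\infty$, and (i) is \eqref{eq:rate}.

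Taking $L=2^jL_\delta$ and using \eqref{eq:w}, we also obtain
\[
\E[H_{f_c-\delta}]\le2w_{L_\delta}+C\sum_{j\ge0}2^{-3j}\,w_{2^{j+1}L_\delta}
\le Cw_{L_\delta}.
\]
For $d\le3$ we have $L_\delta\le C(\delta^{-1}|\log\delta|^{1/2})^{2/d}$ and
$w_{L_\delta}\le C\delta L_\delta^2$. For $d\ge4$ we have $L_\delta\le C/\delta$. In
both cases (ii) follows.

\subsubsection*{Step 4: the critical interface for $d\ge5$}
Extend the pair $(F,U[0])$ periodically from $Q_N$ to $\Z^d$, and let $\nu_N$ be its
law on the Polish space $(C(\R)\times\R)^{\Z^d}$. This law is translation invariant.
Under $\nu_N$ each column has law $\mu$ and, by Theorem~\ref{thm:DR} and
Lemma~\ref{lem:green}, each height satisfies
$\E[e^{\lambda u_x}]\le e^{C\lambda^2}$. The sequence $(\nu_N)$ is therefore tight.

Let $\nu$ be a limit point. It is translation invariant, its columns are independent
with law $\mu$, and the exponential bound persists by Fatou's lemma. The map
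$(F,u)\mapsto-\Delta u_0+F_0(u_0)$ is continuous. Under $\nu_N$ it is equal to
$f_N-N^{-2}u_0$, which converges to $f_c$ in probability. Hence it equals $f_c$
almost surely under $\nu$, and (iii) follows by translation invariance. \qed

\subsection{Proof of the three lemmas}\label{sec:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:pin}]
We may assume that $z=0$. Take $p_x=w_N(1+4\|x\|^2/N^2)$ and $\beta=U[p]$. By
\eqref{eq:good}, we have $\|\beta-p\|_\infty\le w_N$ with the required probability.
On this event $\beta\ge0$, $\beta_0\le2w_N$, and $\beta\ge4w_N$ on $\partial Q_N$. The
operators $\Delta^{\rm per}$ and $\Delta$ agree at the sites of $Q_{N-1}$, where the
equation satisfied by $\beta$ reads
\[
-\Delta\beta+F(\beta)=f_N-\Delta p-N^{-2}(\beta-p)\ge f_N-8d\eps_N-\eps_N .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:depin}]
Take
\[
p_x=3R\prod_{i=1}^d\cos^2\Big(\frac{\pi x_i}{2N}\Big)-R .
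\]
Then $p\le p_0=2R$, and $p=-R$ on $\partial Q_N$. The periodic second difference of
$\cos^2(\pi j/2N)$ is at least $-\pi^2/(2N^2)$ for $|j|<N$, and is non-negative for
$j=\pm N$. Therefore
\[
A_Np\le\Big(2+\frac{3d\pi^2}2\Big)\frac R{N^2}\le\frac{C_2R}{N^2}.
\]
Write $U=U[p]$. By \eqref{eq:good}, with the required probability we have $U_0\ge R$,
and $U\le0$ on $\partial Q_N$.

On this event, let $v$ be as in the statement. We claim that $v'=\min(U,v)$ is a
supersolution for $(F,f_N\one+A_Np)$. At a site where $v'_x=U_x$, the inequality
follows from \eqref{eq:touch}. At any other site $0\le v_x<U_x$, so $x\in Q_{N-1}$,
and \eqref{eq:touch} gives
\begin{align*}
(A_Nv')_x+F_x(v'_x)&\ge N^{-2}v_x-\Delta v_x+F_x(v_x)\\
&\ge f_N+C_2R/N^2\ge f_N+(A_Np)_x .
\end{align*}
This proves the claim. Since $U$ is the smallest supersolution, we get
$v_0\ge v'_0\ge U_0\ge R$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:glue}]
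Let $\beta^z$ be the barrier at $z$, and define
\[
v_x=\min\big\{\beta^z_x\;:\;z\in D,\ x\in z+Q_{N(z)}\big\},\qquad x\in D .
\]
The choice $z=x$ shows that $v_x\le2w_{N(x)}$. Fix $x$, and let $z$ achieve the
minimum. By \eqref{eq:slow} we have $\beta^z_x\le2w_{N(x)}<4w_{N(z)}$, so that
$x\in z+Q_{N(z)-1}$. If the neighbors of $x$ belong to $D$, then $v\le\beta^z$ at
each of them, while $v_x=\beta^z_x$. Hence
\[
-\Delta v_x+F_x(v_x)\ge-\Delta\beta^z_x+F_x(\beta^z_x)
\ge f_{N(z)}-C_1\eps_{N(z)} .\qedhere
\]
\end{proof}

\appendix

\section{Green function estimates}\label{app:green}

\begin{proof}[Proof of Lemma~\ref{lem:green}]
In both settings the smallest eigenvalue $\lambda_1$ of $A$ lies between $cN^{-2}$ and
$CN^{-2}$. The lower bound follows from
\[
\max_zB(z)\ge|Q_N|^{-1}\operatorname{Tr}(A^{-2})\ge|Q_N|^{-1}\lambda_1^{-2}.
\]

In the periodic setting $B(z)$ does not depend on $z$. The eigenvalues of $A_N$ are
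\[
N^{-2}+4\sum_{i=1}^d\sin^2\Big(\frac{\pi j_i}{2N+1}\Big)\ge cN^{-2}(1+\|j\|^2),
\qquad j\in Q_N,
\]
so that
\[
B(z)=|Q_N|^{-1}\operatorname{Tr}(A_N^{-2})
\le CN^{4-d}\sum_{j\in Q_N}(1+\|j\|^2)^{-2}\le Cb_N .
\]

In the Dirichlet setting, let $A'=A+N^{-2}I$. As $\lambda_1\ge cN^{-2}$, the spectral
theorem gives $B(z)=(A^{-2})_{zz}\le C((A')^{-2})_{zz}$. The matrix $A'-A_N$ has
non-negative entries, hence so does
\[
A_N^{-1}-(A')^{-1}=A_N^{-1}(A'-A_N)(A')^{-1}.
\]
Thus $((A')^{-2})_{zz}\le(A_N^{-2})_{zz}\le Cb_N$.
\end{proof}

For the matrix of Remark~\ref{rem:long}, the eigenvalues are of order
$N^{-\alpha}(1+\|j\|^\alpha)$. The periodic computation then shows that $B(z)$ is of
order $N^{2\alpha-d}$ if $d<2\alpha$, and is bounded if $d>2\alpha$.

\end{document}
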